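\documentclass[11pt]{article}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[margin=1.2in]{geometry}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{proposition}[lemma]{Proposition}
\newtheorem*{theorem}{Theorem}
\newtheorem{corollary}{Corollary}
\numberwithin{equation}{section}
\newcommand{\QQ}{\mathbb Q}
\newcommand{\PP}{\mathbb P}
\newcommand{\OO}{\mathcal O}
\newcommand{\WW}{\mathcal W}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\Gal}{Gal}

\title{A square root bound in the effective hyperelliptic Shafarevich theorem}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Let $C$ be a hyperelliptic curve of genus $g$ over a number field $K$, with good reduction outside $S$, and let $N_S$ be the product of the norms of the primes in $S$. We prove that $C$ has an integral Weierstrass model of logarithmic height $O(N_S^{g^2+\eps})$, with an effective constant which is polynomial in the discriminant of $K$. No rational Weierstrass point is needed. More precisely, the height is at most the square root of an Artin conductor attached to $C$, up to a subpolynomial factor. We also show that the best possible bound, which is logarithmic, is equivalent to the weak $abc$ conjecture for number fields of bounded degree.
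\end{abstract}

\section{Introduction}

Let $K$ be a number field of degree $d$, with ring of integers $\OO_K$ and absolute discriminant $D_K$. Let $S$ be a finite set of places of $K$, let $N_S$ be the product of the norms of its finite places, and let $g\geq1$. Von K\"anel \cite{vK1} proved that every hyperelliptic curve $C$ over $K$ of genus $g$ with good reduction outside $S$ has a Weierstrass model
$$Y^2=f(X),\qquad f\in\OO_K[X],$$
whose height $h(f)$ is effectively bounded in terms of $K$, $S$ and $g$. If $C$ has a $K$-rational Weierstrass point, then $N_S$ appears in his bound with the exponent $6g(4g^2-1)d^2$. If not, then his bound is not polynomial in $N_S$. The main purpose of this article is to prove in both cases the effective estimate
\begin{equation}\label{eq:intro}
h(f)\leq c(g,d,\eps)\,N_S^{g^2+\eps}D_K^{(g+1)(2g-1)/2+\eps},\qquad \eps>0 .
\end{equation}
For curves of genus two over $\QQ$ this replaces the exponent $180$ by $4+\eps$.

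The exponent $g^2$ is needed only for the primes which ramify in the field of definition of the Weierstrass points. All other primes enter with the exponent $\eps$. We deduce that the logarithm of the minimal discriminant of $C$ is $O(N_C^{g-1/2+\eps})$, for $N_C$ the conductor of $C$.

Our proofs do not use lower bounds for logarithmic forms. Like Par\v{s}in \cite{Par}, Oort \cite{Oo} and de Jong and R\'emond \cite{dJR}, we study the cross ratios of the branch points. To bound them we develop a variant of the method which Zhang \cite{Zh} and Pasten \cite{Pa2} recently introduced for the $abc$ problem over $\QQ$, and we combine it with a packing argument in Arakelov class groups.

The paper is organized as follows. In section \ref{secprelim} we define two invariants $\mu_C$ and $Q_C$, and in section \ref{secstat} we state the results and compare them with earlier work. In section \ref{secmodels} we construct a Weierstrass model whose height is linear in $\mu_C$, $\log N_S$ and $\log D_K$. It then remains to bound the height of a cross ratio $z$. In section \ref{secineq} we prove a height inequality. It says that numbers which imitate distinct fractional powers of $z$ cannot satisfy a short additive congruence at all places where $z$ is close to $1$. In section \ref{seccross} we show that such numbers and such a congruence exist once $h(z)$ is somewhat larger than $Q_C^{1/2}$. The proofs are completed in section \ref{secproofs}.

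We use the following conventions. For a place $v$ of a number field $E$, the absolute value $|\cdot|_v$ extends a standard one of $\QQ$, and $d_v=[E_v:\QQ_v]/[E:\QQ]$. If $v$ is finite, then $N(v)$ is its norm. The height of a tuple $(a_i)$ is $\sum_v d_v\log\max(1,\max_i|a_i|_v)$, and the height of a polynomial is that of its tuple of coefficients. It is at least the projective height used in \cite{vK1}. All implied constants are effective. Outside section \ref{secineq} they depend only on $g$, $d$ and the parameters shown as subscripts.

\section{Geometric preliminaries}\label{secprelim}

In this section we introduce the objects which appear in the results. We write $n=2g+2$ and $\nu=n(n-3)/2=(g+1)(2g-1)$.

As in \cite{vK1}, a hyperelliptic curve $C$ over $K$ is a smooth, projective, geometrically connected curve of genus $g\geq1$ which admits a morphism $\varphi:C\to\PP^1_K$ of degree two. We fix $\varphi$. If $g=1$ and $C(K)\neq\emptyset$, then we take $\varphi$ ramified at a rational point. Thus $C$ has a $K$-rational Weierstrass point in the sense of \cite{vK1} if and only if one of the branch points $P_1,\dots,P_n\in\PP^1(\bar K)$ is $K$-rational.

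A coordinate on $\PP^1_K$ gives an equation $Y^2=f(X)$ of $C$ and a binary form $F(X,Z)=Z^nf(X/Z)$. The other equations belonging to $\varphi$ are given by the forms $\gamma^2F\circ\phi$ with $\gamma\in K^\times$ and $\phi\in\GL_2(K)$. Discriminants transform by
\begin{equation}\label{eq:disc}
\Delta(\gamma F\circ\phi)=\gamma^{2n-2}(\det\phi)^{n(n-1)}\Delta(F).
\end{equation}
If $f\in\OO_K[X]$, then $\WW(f)$ denotes the corresponding Weierstrass model over $\OO_K$. Its discriminant is $\Delta=2^{4g}\Delta(F)$ and its height is $h(\WW(f))=h(f)$.

Let $v\nmid2$ be a finite place of good reduction, and let $\pi_v$ be a uniformizer of the valuation ring $\OO_v$ of $K_v$. Then $\varphi$ extends to a double cover of a projective line by the smooth model. Hence there are $\phi_v\in\GL_2(K_v)$ and $k_v\in\mathbb Z$ such that
\begin{equation}\label{eq:good}
\pi_v^{-2k_v}F\circ\phi_v\ \text{ has coefficients in $\OO_v$ and discriminant in $\OO_v^\times$,}
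\end{equation}
see \cite{Liu} and \cite[Section 2]{vK1}.

Let $L=K(P_1,\dots,P_n)$, and view $G=\Gal(L/K)$ as a group of permutations of $\{1,\dots,n\}$. Write $[ij]$ for the determinant of homogeneous coordinates of $P_i$ and $P_j$. For distinct $i,j,k,l$ we have the cross ratio
$$z_{ijkl}=\frac{[ij][kl]}{[ik][jl]}=1-z_{ilkj}\in L,\qquad\text{and we put}\quad \mu_C=\max h(z_{ijkl}).$$
Suppose that $S$ contains the places of bad reduction and those above $2$. By (\ref{eq:good}), the extension $L/K$ is unramified at the finite places outside $S$, and all cross ratios are $S$-units, that is, units at the finite places not above $S$. Dedekind's discriminant theorem then gives
\begin{equation}\label{eq:DL}
\log D_L\ll\log(3N_SD_K).
\end{equation}

Let $A$ be the \'etale $K$-algebra of $G$-equivariant families $(\alpha_i)_{1\leq i\leq n}$ in $L$. Let $B$ be the algebra of $G$-equivariant families $(\beta_{ij})$ indexed by the unordered pairs of distinct indices. We denote by $D_A$ and $D_B$ the products of the absolute discriminants of their field factors, and we define
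$$Q_C=D_B/D_A .$$
The map $(x_i)\mapsto(x_i+x_j)$ embeds the permutation representation on points in the one on pairs. The quotient $V$ has dimension $\nu$. By the conductor-discriminant formula, $Q_C$ is $D_K^\nu$ times the norm of the Artin conductor of $V$. In particular $Q_C\geq D_K^2$.

\section{Statement of the results}\label{secstat}

In this section we state and discuss the theorem and two corollaries. Let $T$ consist of the places in $S$, the places above $2$, and the finite places $v$ with $N(v)\leq\sqrt{D_K}$. Let $\OO_T$ be the ring of $T$-integers.

\begin{theorem}
Let $C$ be a hyperelliptic curve over $K$ of genus $g$ with good reduction outside $S$. Then $C$ has a Weierstrass model $\WW(f)$ over $\OO_K$ with discriminant in $\OO_T^\times$, where $f$ is monic of degree $2g+1$ if $C$ has a $K$-rational Weierstrass point and $f$ has degree $2g+2$ otherwise, such that
\begin{itemize}
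\item[(i)] $h(\WW(f))\ll\mu_C+\log(3N_SD_K)$,
\item[(ii)] $h(\WW(f))\ll_\eps (N_SD_K)^\eps\,Q_C^{1/2}\ll N_S^{g^2+\eps}D_K^{\nu/2+\eps}$ for every $\eps>0$.
\end{itemize}
\end{theorem}

One may replace $T$ by any finite $T'\supseteq S$ such that $\OO_{T'}$ is a principal ideal domain in which $2$ is invertible. This adds $O(D_K\log N_{T'})$ to the bounds. The sets used in \cite{vK1} satisfy $\log N_{T'}\ll(\log 3N_SD_K)^2$, and so (ii) holds for them as it stands. We also note that (ii) gives the bound $O(N_S^\eps)$ for the curves whose branch points lie in a fixed number field.

Let $\Delta_C$ be the norm of the minimal discriminant of $C$, and let $N_J$ be the norm of the conductor of its Jacobian $J$. Following \cite{vK2}, let $N_C$ be the product of $N_J$ and of the norms of the places where $C$ has bad reduction and $J$ has good reduction.

\begin{corollary}\label{cor1}
Every hyperelliptic curve $C$ over $K$ of genus $g$ has a Weierstrass model $\WW(f)$ over $\OO_K$ with
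$$\log\Delta_C\ll 1+h(\WW(f))\ll_\eps N_C^{\,g-1/2+\eps}D_K^{\nu/2+\eps}.$$
\end{corollary}

We now compare these results with the literature. The bounds of \cite{vK1} were described in the introduction; in them the exponent of $D_K$ grows with the class number of $\OO_S$. Evertse and Gy\H{o}ry returned to the problem in \cite[Chapter 18]{EG} with their sharper reduction theory of binary forms. For the cross ratios, Javanpeykar and von K\"anel \cite[Section 5]{JK} give $\mu_C\ll(N_SD_K)^{d(5g)^5}$. For $\log\Delta_C$, von K\"anel \cite[Section 3]{vK2} obtains the exponent $(8gd)^4\log(3h_K)$ of $N_C$ when there is a rational Weierstrass point, where $h_K$ is the class number. He obtains the exponent $96dg^4$ for a related discriminant of semi-stable curves. These works apply $\mathfrak p$-adic logarithmic forms in fields generated by up to four branch points. The size of the residue fields then already forces an exponent of order $g^4$ in general. On the other hand, most of their constants are explicit, while we have not computed ours. For elliptic curves over $\QQ$ with integral $j$-invariant, a square root bound in the conductor is due to Pasten \cite{Pa1}.

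Part (i) was proved in \cite[Proposition 4.1]{vK2} for $K=\QQ$ and curves with a rational Weierstrass point, with a larger invariant in place of $\mu_C$. As explained there, the size of fundamental units obstructs that proof over other fields. For fixed $K$, part (i) has the correct order of magnitude. Indeed, the $P_i$ are the zeros of $F$, and each place of bad reduction divides $\Delta$. So if $S$ is the set of these places, then every model satisfies
\begin{equation}\label{eq:lower}
\mu_C+\log N_S\ll1+h(\WW(f)).
\end{equation}

The best one can hope for in place of (\ref{eq:intro}) is therefore a logarithmic bound. We do not prove such a bound, but we determine exactly what it requires. Consider the following weak form of the $abc$ conjecture, see \cite[Section 3]{vK2}.

\medskip
\noindent$(abc)^*$ \ \emph{For each $\ell$ there is a constant $c_\ell$ such that $h(z)\leq c_\ell\log(3N_UD_E)$ whenever $E$ is a number field of degree at most $\ell$, $U$ is a finite set of places of $E$, and $z,1-z\in\OO_U^\times$.}

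\begin{corollary}\label{cor2}
Fix $g\geq1$. Then $(abc)^*$ holds if and only if, for all $K$ and $S$, the model in the theorem can be chosen with $h(\WW(f))\leq c(g,d)\log(3N_SD_K)$. The constants $c(g,d)$ are effective if the $c_\ell$ are.
\end{corollary}

Two proofs of an effective form of Vojta's conjecture for points of bounded degree, which contains $(abc)^*$, were announced in December 2026, one of them by OpenAI; see the account in \cite{An}. We have not checked them and we do not use them. If they are correct, then Corollary \ref{cor2} gives the logarithmic bound effectively.

Finally we describe what our method owes to others. Three ideas come from Pasten's paper \cite{Pa2}, which builds on Zhang's \cite{Zh}: to apply the box principle to fractional powers of $z$, to use auxiliary polynomials whose exponents lie in a thin slab, and to form a determinant from a positive proportion of the derivatives. Fractional powers occur earlier in Bombieri's work \cite{Bo}, and semistability entered Diophantine approximation with Faltings and W\"ustholz \cite{FW}. Our Proposition \ref{propineq} is a dual form of \cite[Lemma 3.1]{Pa2} with a different zero estimate. It needs a single additive congruence, which can be found in $L$ without losing a factor $D_L^{1/2}$. The factor $Q_C^{1/2}$ is essentially the volume of the class group of the torus whose characters are the cross ratios, in accordance with Ono's theory \cite{On}. The box principle in this group is the only step which prevents a bound $O(N_S^\eps)$ for all curves over $K$.

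\medskip
In sections \ref{secmodels} and \ref{seccross} the curve $C$ has good reduction outside $S$, and we assume that $S$ contains the places above $2$. This multiplies $N_S$ by at most $2^d$.

\section{Weierstrass models of small height}\label{secmodels}

In this section we first discuss generators of ideals. Then we prove Proposition \ref{propmodel}, which reduces the theorem to a bound for $\mu_C$.

We use two consequences of Minkowski's theorems. First, a number field $E$ of bounded degree has a $\QQ$-basis of algebraic integers whose conjugates are $O(D_E^{1/2})$. Second, let $\mathfrak a$ be a fractional ideal of $K$ and let $r_v>0$, for $v\mid\infty$, satisfy $\prod r_v^{dd_v}=N(\mathfrak a)\sqrt{D_K}$. Then
\begin{equation}\label{eq:mink}
\text{there is a nonzero }\alpha\in\mathfrak a\text{ with }|\alpha|_v\leq r_v\text{ for all }v\mid\infty .
\end{equation}

For $\omega\geq0$, we call a finite set $T'\supseteq S$ \emph{$\omega$-admissible} if every nonzero ideal $\mathfrak a\subseteq\OO_K$ contains a generator $\alpha$ of $\mathfrak a\OO_{T'}$ with $h(\alpha)\leq\log N(\mathfrak a)+\omega$.

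\begin{lemma}\label{lemadm}
The set $T$ is $(\log D_K)$-admissible. If $T'\supseteq S$ and $\OO_{T'}$ is a principal ideal domain, then $T'$ is $\omega$-admissible with $\omega\ll D_K\log N_{T'}$.
\end{lemma}

\begin{proof}
Apply (\ref{eq:mink}) with equal $r_v$. Then $h(\alpha)\leq\log(N(\mathfrak a)\sqrt{D_K})$. The integral ideal $\alpha\mathfrak a^{-1}$ has norm at most $\sqrt{D_K}$, so it is supported on $T$.

In the second case the primes of $T'$ generate the class group. Hence $\mathfrak a\mathfrak c=\alpha\OO_K$ for an integral ideal $\mathfrak c$ supported on $T'$ with $N(\mathfrak c)\leq N_{T'}^{h_K}$. After multiplying $\alpha$ by a unit we have $h(\alpha)\leq\log N(\mathfrak a\mathfrak c)+O(R_K)$, for $R_K$ the regulator \cite[Lemma 3]{GY}. Both $h_K$ and $R_K$ are $O(D_K)$.
\end{proof}

\begin{proposition}\label{propmodel}
Let $T'$ be $\omega$-admissible. Then $C$ has a Weierstrass model $\WW(f)$ over $\OO_K$ with discriminant in $\OO_{T'}^\times$ and
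$$h(f)\ll\mu_C+\log(3N_SD_K)+\omega .$$
Here $f$ is monic of degree $2g+1$ if $C$ has a $K$-rational Weierstrass point, and of degree $2g+2$ otherwise.
\end{proposition}

\begin{proof}
We call a number, vector or polynomial \emph{small} if its height is $O(\mu_C+\log(3N_SD_K)+\omega)$, and an integral ideal small if its norm is. Smallness is preserved by boundedly many algebraic operations.

In a first step we find a coordinate on $\PP^1_K$ in which the branch points are small. Let $t$ be the coordinate on $\PP^1_L$ which maps $P_1,P_2,P_3$ to $0,1,\infty$. The other $t(P_i)$ are cross ratios. For $\sigma\in G$ the coordinate $\sigma(t)$ maps three branch points to $0,1,\infty$, so it is a fractional linear function of $t$ with small coefficients.

Let $\mathfrak g$ be the $K$-space of regular vector fields on $\PP^1_K$. We measure elements of $\mathfrak g\otimes L$ in the basis $\xi_i=t^i\partial/\partial t$, $i=0,1,2$. Then all $\sigma(\xi_i)$ are small. By (\ref{eq:DL}) the field $L$ has a small $\QQ$-basis $(b_j)$. The traces $\sum_\sigma\sigma(b_j\xi_i)$ span $\mathfrak g$, and hence $\mathfrak g$ has a small $K$-basis.

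The discriminant $b^2-4ac$ of $(a+bt+ct^2)\partial/\partial t$ does not depend on the coordinate. It is therefore an isotropic quadratic form on $\mathfrak g$, with small coefficients in this basis. By Vaaler's theorem \cite{Va}, an isotropic ternary quadratic form $\Phi$ over $K$ has a nontrivial zero of height $O(h(\Phi)+\log 3D_K)$. We obtain a small isotropic $\xi\neq0$ in $\mathfrak g$. Linear algebra gives a small $\xi'\in\mathfrak g$ which is orthogonal and not proportional to $\xi$. In a suitable coordinate $x$ over $K$ we have $\xi=\partial/\partial x$ and $\xi'=(a+bx)\partial/\partial x$ with $b\neq0$. Thus $X=\xi'/\xi$ is a coordinate on $\PP^1_K$, and it is a fractional linear function of $t$ with small coefficients. So the finite $X(P_i)$ are small. If some $P_i$ is $K$-rational, then we move it to $\infty$ by a further small transformation.

In a second step we find a small equation. Let $f_1\in K[X]$ be the monic polynomial whose roots are the finite $X(P_i)$, and let $F_1=Z^nf_1(X/Z)$. Then $C$ is given by $Y^2=cf_1(X)$ for some $c\in K^\times$. Let $v\notin S$ be a finite place at which $F_1$ is integral with unit discriminant, and apply (\ref{eq:good}) to $cF_1$. The matrix $\phi_v$ maps $n\geq3$ points with distinct reductions to points with distinct reductions, so it lies in $K_v^\times\GL_2(\OO_v)$. Since $n$ is even, it follows that $\ord_v(c)$ is even. Hence $c\OO_K=\mathfrak a\mathfrak b^2$ with $\mathfrak a$ integral, squarefree and small. By (\ref{eq:mink}) there is a nonzero $\gamma\in\mathfrak b^{-1}$ with $|c\gamma^2|_v\leq(N(\mathfrak a)D_K)^{1/d}$ for all $v\mid\infty$. Then $c\gamma^2$ is a small algebraic integer. After clearing denominators with a square, we get an equation of $C$ whose binary form $F$ is small and has coefficients in $\OO_K$.

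In a third step we make the discriminant a $T'$-unit. Let $v\notin T'$ be finite. In (\ref{eq:good}) we scale $\phi_v$ so that $\phi_v=U\operatorname{diag}(1,\pi_v^{e_v})U'$ with $U,U'\in\GL_2(\OO_v)$ and $e_v\geq0$. Write $F\circ U=\sum a_iX^{n-i}Z^i$. The form with coefficients $a_i\pi_v^{ie_v-2k_v}$ is integral with unit discriminant, so one of its last two coefficients is a unit. This gives $2k_v\geq(n-1)e_v$. By (\ref{eq:disc}) we have $\ord_v\Delta(F)=(n-1)(4k_v-ne_v)$, and we deduce
\begin{equation}\label{eq:ek}
0\leq e_v,k_v\leq\ord_v\Delta(F).
\end{equation}

Let $\Lambda$ be the lattice of vectors in $\OO_K^2$ which lie in $\phi_v\OO_v^2$ for all finite $v\notin T'$. It contains $\Delta(F)\OO_K^2$. Thus the ideal $\{a:(a,0)\in\Lambda\}$ and the second projection of $\Lambda$ are small ideals. They contain small elements $\alpha$ and $\delta$, respectively, which generate them over $\OO_{T'}$. Choose $\beta$ with $(\beta,\delta)\in\Lambda$. On reducing $\beta$ modulo $\Delta(F)\OO_K$, by means of a $\QQ$-basis of $K$ consisting of small integers, we may assume that $\beta$ is small. The columns of
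$$\phi=\begin{pmatrix}\alpha&\beta\\0&\delta\end{pmatrix}$$
form a basis of $\Lambda\otimes\OO_{T'}$, so $\phi\in\phi_v\GL_2(\OO_v)$ for $v\notin T'$. By (\ref{eq:ek}) there is a small $\gamma$ with $\ord_v\gamma=k_v$ for all finite $v\notin T'$. Then $\gamma^{-2}F\circ\phi$ is small, with coefficients in $\OO_{T'}$ and discriminant in $\OO_{T'}^\times$. Let $f_2$ be the corresponding polynomial.

It remains to clear denominators. The denominator ideal of a small polynomial over $\OO_{T'}$ is small and supported on $T'$, so by admissibility it contains a small $T'$-unit $u$. If no $P_i$ is $K$-rational, then $f_2$ has degree $n$ and we take $f=u^2f_2$. Otherwise $f_2$ has degree $n-1$, since $\phi$ fixes $\infty$. Its leading coefficient $a$ is a $T'$-unit, because $a^2$ divides the discriminant. Then $f_3(X)=a^{n-2}f_2(X/a)$ is monic, and we take $f(X)=u^{2n-2}f_3(X/u^2)$ with $u$ chosen for $f_3$. These operations preserve the curve and multiply the discriminant by $T'$-units.
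\end{proof}

\section{A height inequality}\label{secineq}

In this section we prove Proposition \ref{propineq}. Here $L$ is an arbitrary number field, $m\geq2$ is an integer, and implied constants depend only on $m$.

Let $q$ be a positive integer, let $a_1,\dots,a_m$ be distinct integers in $[0,q)$, and put $\lambda_i=a_i/q$. For $z\in L\setminus\{0,1\}$ let $\Sigma(z)$ consist of the finite places with $|z-1|_v<1$ and the infinite places with $|z-1|_v<1/2$. For $w\in L^m$ we define
$$\|w\|_v=\begin{cases}\max_i|w_i|_v|z|_v^{-\lambda_i}&\text{if }v\notin\Sigma(z),\\[2pt]
\max\bigl(\max_i|w_i|_v|z|_v^{-\lambda_i},\ |w_1+\dots+w_m|_v|z-1|_v^{-1/q}\bigr)&\text{if }v\in\Sigma(z).\end{cases}$$

\begin{proposition}\label{propineq}
There is an effective constant $c(m)$, depending only on $m$, such that every nonzero $w\in L^m$ satisfies
$$\sum_vd_v\log\|w\|_v\geq\frac{h(z)}{4mq}-c(m).$$
\end{proposition}

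We begin with the auxiliary polynomials. Put $k=8mq$, $b=8m-5$ and $Z=X_1+\dots+X_m$. A form $P$ of degree $k$ in $X=(X_1,\dots,X_m)$ with coefficients in $\QQ[t,t^{-1}]$ can be written in the two ways
$$P=\sum_{x,y}c_{x,y}\,t^xX^y=\sum_yp_y(t)\,Z^{y_1}X_2^{y_2}\cdots X_m^{y_m},$$
where $y$ runs over the multi-indices with $|y|=k$. Let $\mathcal P$ be the $\QQ$-space of those $P$ which satisfy
\begin{align}
0\leq x+\lambda\cdot y\leq b\quad&\text{whenever }c_{x,y}\neq0,\label{eq:slab}\\
\ord_{t=1}p_y\geq(k-y_1)/q\quad&\text{for all }y.\label{eq:vanish}
\end{align}

The next lemma is our zero estimate. The slope of a vector bundle on a smooth projective curve is its degree divided by its rank. We use that a bundle which is not semistable has a unique maximal destabilizing subbundle, and that in characteristic zero duals and symmetric powers of semistable bundles are semistable \cite[Section 6.4]{La}.

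\begin{lemma}\label{lemzero}
For $z\in\bar\QQ\setminus\{0,1\}$, the forms $P(z,X)$ with $P\in\mathcal P$ span the space of all forms of degree $k$ over $\bar\QQ$.
\end{lemma}

\begin{proof}
We work over $\bar\QQ$. Let $\pi:\mathcal X\to\PP^1$ be the smooth projective curve with function field $\bar\QQ(\tau,\tau')$, where $\tau^q=t$ and $\tau'^q=t-1$. This is a Galois cover of degree $q^2$; let $\Gamma$ be its group. There are $q$ points above $t=1$, and $\tau'$ is a uniformizer at each of them.

Let $\mathcal E_0\subset\bar\QQ(\mathcal X)^m$ be the trivial bundle with basis $\tau^{a_1}e_1,\dots,\tau^{a_m}e_m$, for $(e_i)$ the standard basis. Let $\mathcal E\subset\mathcal E_0$ be the subsheaf of sections $w$ for which $w_1+\dots+w_m$ vanishes at the points above $t=1$. It has degree $-q$. Both sheaves are stable under the coordinatewise action of $\Gamma$.

We claim that $\mathcal E$ is semistable. If not, let $\mathcal G$ be its maximal destabilizing subbundle, so that $\deg\mathcal G>-q$, and let $\mathcal G_0$ be the saturation of $\mathcal G$ in $\mathcal E_0$. By uniqueness $\mathcal G$ is $\Gamma$-stable, so its generic fibre is defined over $\bar\QQ(t)$. In the basis $(\tau^{a_i}e_i)$, the Pl\"ucker coordinates of $\mathcal G_0$ can therefore be taken in $\bar\QQ(\tau)$. They define a morphism from $\mathcal X$ to a projective space, which pulls back $\OO(1)$ to a bundle of degree $-\deg\mathcal G_0<q$. This morphism factors through $\tau:\mathcal X\to\PP^1$, which has degree $q$. Hence it is constant.

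So $\mathcal G_0$ is generated by a $\Gamma$-stable subspace of $\bigoplus\bar\QQ\,\tau^{a_i}e_i$. The group $\Gamma$ acts on the $\tau^{a_i}e_i$ by distinct characters, and thus $\mathcal G_0$ is generated by some of these vectors. But then $w_1+\dots+w_m$ is nonzero on the fibre of $\mathcal G_0$ at every point above $t=1$. This gives $\deg\mathcal G=-q$, a contradiction.

It follows that
$$\mathcal F=\operatorname{Sym}^k(\mathcal E^\vee)\otimes\pi^*\OO\bigl(b[\infty]-8m[1]\bigr)$$
is semistable of slope $kq/m+q^2(b-8m)=3q^2$. Its rational sections are the forms of degree $k$ in $X$ over $\bar\QQ(\mathcal X)$. The local sections with coefficients in $\bar\QQ(t)$ form a vector bundle $\mathcal F_0=(\pi_*\mathcal F)^\Gamma$ on $\PP^1$.

A local basis of $\mathcal E^\vee$ is $Z/\tau',X_2,\dots,X_m$ above $t=1$, and $(\tau^{-a_i}X_i)$ elsewhere. So $\mathcal F_0$ is defined at $t=0$ and $t=\infty$ by the two inequalities in (\ref{eq:slab}), at $t=1$ by (\ref{eq:vanish}), and elsewhere by the regularity of the coefficients. In particular $H^0(\PP^1,\mathcal F_0)=\mathcal P\otimes\bar\QQ$. Passing from $\mathcal F$ to $\mathcal F_0$ rounds the prescribed orders at $0,1,\infty$ up to integers, and therefore
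$$\mathcal F\subseteq\pi^*\bigl(\mathcal F_0([0]+[1]+[\infty])\bigr).$$
Now $\mathcal F_0$ is a direct sum of line bundles. If $\OO(e)$ is one of them, then we get a nonzero map $\mathcal F\to\pi^*\OO(e+3)$. Semistability gives $q^2(e+3)\geq3q^2$, that is, $e\geq0$. Hence $\mathcal F_0$ is generated by its global sections, and the lemma follows on taking the fibre at $z$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{propineq}]
Put $k'=k/2=4mq$. Let $M$ and $M'$ be the numbers of monomials in $X$ of degrees $k$ and $k'$. Then $M\leq2^mM'$ and $\log M\ll k$.

We first choose a basis of $\mathcal P$. At most $8mM$ pairs $(x,y)$ satisfy (\ref{eq:slab}), and they have $|x|\leq k$. On expanding $t^kP$ in powers of $t-1,Z,X_2,\dots,X_m$, we see that (\ref{eq:vanish}) amounts to at most $8mM$ linear equations in the $c_{x,y}$, with integer coefficients of size $e^{O(k)}$. By Bombieri and Vaaler \cite[Theorem 2]{BV}, the kernel of an integer matrix $\mathbf A$ with independent rows has a basis of integer vectors, the product of whose maximum norms is at most $\det(\mathbf A\mathbf A^{t})^{1/2}$. With Hadamard's inequality we obtain a basis $(P_j)$ of $\mathcal P$ with integer coefficients such that
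\begin{equation}\label{eq:siegel}
\sum_j\log|P_j|\ll kM',
\end{equation}
where $|P_j|\geq1$ is the largest absolute value of a coefficient. The same bound holds for every subset of this basis.

For a form $F$ of degree $k$, let $F^*$ be the homogeneous part of degree $k'$ of $F(w+X)$. Up to a nonzero constant, $F^*$ is the $k'$-th derivative of $F$ in the direction $w$. So $F\mapsto F^*$ maps onto the forms of degree $k'$. By Lemma \ref{lemzero} we may number the basis so that the forms $P_j(z,X)^*$, $1\leq j\leq M'$, are linearly independent. Let $\mathcal D\in L^\times$ be the determinant of their coefficients.

We now estimate $\mathcal D$ at each place $v$. Put $C_{j,v}=1$ if $v$ is finite and $C_{j,v}=e^{O(k)}|P_j|$ if $v$ is infinite. The coefficient of $X^\beta$ in $P_j(z,X)^*$ is $\sum c_{x,y}\binom y\beta z^xw^{y-\beta}$. By (\ref{eq:slab}) and $|w_i|_v\leq\|w\|_v|z|_v^{\lambda_i}$, its absolute value is at most
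$$C_{j,v}\,\|w\|_v^{k'}\max(1,|z|_v)^b\,|z|_v^{-\lambda\cdot\beta}.$$
The mean of each $\beta_i$ over the multi-indices with $|\beta|=k'$ is $k'/m=4q$. Using (\ref{eq:siegel}) we get
\begin{equation}\label{eq:loc1}
\frac{\log|\mathcal D|_v}{M'}\leq k'\log\|w\|_v+b\log^+|z|_v-4q\Bigl(\sum_i\lambda_i\Bigr)\log|z|_v+\epsilon_v,
\end{equation}
where $\epsilon_v=0$ for finite $v$ and $\epsilon_v=O(k)$ for infinite $v$.

For $v\in\Sigma(z)$ we use instead the variables $Z,X_2,\dots,X_m$. This change of variables has determinant one, so it does not alter $\mathcal D$. Put $\eta_v=|z-1|_v^{1/q}$. We have $|z|_v=1$ if $v$ is finite, and $1/2<|z|_v<2$ if $v$ is infinite. The expansion of $t^kp_y$ in powers of $t-1$ and (\ref{eq:vanish}) give $|p_y(z)|_v\leq C_{j,v}\eta_v^{k-y_1}$ for the coefficients $p_y$ of $P_j$. Moreover $|Z(w)|_v\leq\eta_v\|w\|_v$. Hence the coefficient of $Z^{\beta_1}X_2^{\beta_2}\cdots X_m^{\beta_m}$ in $P_j(z,X)^*$ is at most $C_{j,v}\|w\|_v^{k'}\eta_v^{k-\beta_1}$. The mean of $(k-\beta_1)/q$ is $8m-4$. The two terms of (\ref{eq:loc1}) which involve $|z|_v$ can here be absorbed in $\epsilon_v$. So for $v\in\Sigma(z)$ we may add $(8m-4)\log|z-1|_v$ to the right-hand side of (\ref{eq:loc1}).

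Finally we have $\sum_{v\in\Sigma(z)}d_v\log|z-1|_v\leq-h(z)+2\log2$. The product formula for $\mathcal D$ and for $z$ gives
$$0\leq k'\sum_vd_v\log\|w\|_v+(8m-5)h(z)-(8m-4)h(z)+O(k).$$
Division by $k'=4mq$ completes the proof.
\end{proof}

\section{Heights of cross ratios}\label{seccross}

In the first part of this section we compare the Arakelov class groups of $A$ and $B$. We then construct many numbers which imitate fractional powers of a cross ratio, and we bound $\mu_C$ in Proposition \ref{propcross}. We return to the notation of section \ref{secprelim}. Let $s$ be the number of finite places in $S$, and put $\ell=d\cdot n!$, so that $[L:\QQ]\leq\ell$. For $E\in\{K,A,B\}$ let $V_E$ be the product of the class numbers and regulators of the field factors of $E$.

\begin{lemma}\label{lemvol}
We have $V_B/V_A\ll Q_C^{1/2}(\log3D_L)^{O(1)}$.
\end{lemma}

\begin{proof}
For $K\subseteq E\subseteq L$ let $\rho_E$ be the residue of $\zeta_E$ at $1$. Let $\rho_A$ and $\rho_B$ be the products of these residues over the field factors, and put $\mathcal L=\log3D_L$. By the class number formula it suffices to show that $\rho_B/\rho_A\ll\mathcal L^{O(1)}$.

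We use the following known facts about the interval $I=[1-1/(4\mathcal L),1)$. The function $\zeta_L$ has at most one zero $\beta$ in $I$, and this zero is simple \cite[Lemma 3]{St}. Every zero of $\zeta_E$ is a zero of $\zeta_L$, by the Aramata--Brauer theorem. If $\beta$ exists, then there is a character $\psi$ of $G$ of order at most two such that $\zeta_E(\beta)=0$ if and only if $\psi$ is trivial on $\Gal(L/E)$ \cite[Theorem 3]{St}. If $x\in I$ and $\zeta_E(x)\leq0$, then $\rho_E\gg1-x$ \cite[Chapter XVI, \S2]{Lang}. Lastly, the convexity bound \cite{Ra} gives $(x-1)\zeta_E(x)\ll\mathcal L^\ell$ on the complex disc $|x-1|\leq1/(2\mathcal L)$. So the derivative of this function is $O(\mathcal L^{\ell+1})$ on $I$.

If $\zeta_E$ has no zero in $I$, then it is negative there, and we get $\mathcal L^{-1}\ll\rho_E\ll\mathcal L^\ell$. If $\zeta_E(\beta)=0$, then $1-\beta\ll\rho_E\ll(1-\beta)\mathcal L^{\ell+1}$. By Frobenius reciprocity, the number of field factors of $A$ of the second kind is the multiplicity of $\psi$ in the permutation representation on points. The same holds for $B$ and pairs. The first representation embeds in the second, so $1-\beta<1$ occurs in our bound for $\rho_B/\rho_A$ with a nonnegative exponent.
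\end{proof}

We recall Arakelov class groups, see \cite{Sc}. The places of $E\in\{K,A,B,L\}$ are those of its field factors. By a \emph{divisor} on $E$ we mean a finitely supported real function $x$ on these places, such that $x(u)$ lies in the value group of $\log|\cdot|_u$ for finite $u$, and such that $\sum d_ux(u)=0$ on each field factor. An element $\alpha\in E^\times$ gives the principal divisor $\dv\alpha=(\log|\alpha|_u)_u$. We call a divisor \emph{$r$-short} if it vanishes at the finite places and has absolute value at most $r$ at the infinite places. Two divisor classes are \emph{within distance $r$} if their difference is represented by an $r$-short divisor.

The group of divisor classes is an extension of the ideal class group by the real torus attached to the unit lattice. For $E\in\{K,A,B\}$ let $\mathcal N_E$ be a maximal set of classes no two of which are within distance $1$. Every class is within distance $1$ of $\mathcal N_E$, and a ball of radius $O(1)$ contains $O(1)$ points of $\mathcal N_E$. Units of bounded degree which are not roots of unity have height $\gg1$, so balls of some radius $\gg1$ embed in the torus. Comparing volumes gives
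\begin{equation}\label{eq:net}
V_E\ll|\mathcal N_E|\ll V_E .
\end{equation}

Through the coordinate maps $A\to L$ and $B\to L$, we view divisors on $A$ and $B$ as $G$-equivariant families $(x_i)$ and $(y_{ij})$ of divisors on $L$. For divisors $x$ on $A$ and $x'$ on $K$ we put
$$\iota(x,x')_{ij}=x_i+x_j+x'.$$
This map is induced by the homomorphism $A^\times\times K^\times\to B^\times$, $(\alpha,\gamma)\mapsto(\gamma\alpha_i\alpha_j)$. It maps principal divisors to principal divisors and, by weak approximation, divisors to divisors on $B$. For $\beta\in B^\times$ and distinct $i,j,k,l$ we put
$$\chi_{ijkl}(\beta)=\frac{\beta_{ij}\beta_{kl}}{\beta_{ik}\beta_{jl}}\in L^\times .$$
We use the same symbol for the corresponding additive map on divisors. Then $\chi_{ijkl}\circ\iota=0$.

\begin{lemma}\label{lemfibre}
Let $y$ be a divisor on $B$. The number of $(x,x')\in\mathcal N_A\times\mathcal N_K$ such that $\iota(x,x')$ is within distance $1$ of $y$ is $O(2^sV_K)$.
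\end{lemma}

\begin{proof}
We first show that if $\beta\in B^\times$ and all $\chi_{ijkl}(\beta)=1$, then $\beta_{ij}=\gamma\alpha_i\alpha_j$ with $\alpha\in A^\times$ and $\gamma\in K^\times$. Indeed, $\beta_{1i}\beta_{1j}/\beta_{ij}$ does not depend on $i,j$. Let $a_1\in\bar K$ be a square root of it and put $a_i=\beta_{1i}/a_1$ for $i>1$. Then $\beta_{ij}=a_ia_j$, and this determines $(a_i)$ up to a common sign. So there is a character $\psi$ of $\Gal(\bar K/K)$ of order at most two with $\sigma(a_i)=\psi(\sigma)a_{\sigma i}$. We take $\gamma$ such that $\sqrt\gamma$ transforms by $\psi$, and $\alpha_i=a_i/\sqrt\gamma$.

For each pair to be counted we choose representing divisors and $\beta\in B^\times$ such that $\iota(x,x')-y-\dv\beta$ is $1$-short. If $\beta$ and $\tilde\beta$ belong to two pairs, then each $\chi_{ijkl}(\beta/\tilde\beta)$ has an $8$-short divisor, and hence bounded height and degree. So the tuple $(\chi_{ijkl}(\beta))$ takes $O(1)$ values, and we restrict to the pairs with a given value. By the first paragraph, we can change the representatives by principal divisors so that $\beta$ is the same for all these pairs. At the cost of a factor $2^s$ we also fix the parity of the order of $x'$ at each finite place in $S$.

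Let $(\xi,\xi')$ be the difference of two remaining pairs. All $\xi_i+\xi_j+\xi'$ are $2$-short, and so all $2\xi_i+\xi'$ are $6$-short. Since $L/K$ is unramified outside $S$, the order of $\xi'$ is even at every finite place outside $S$. It is even on $S$ by our restriction. Hence $\xi''=-\xi'/2$ is a divisor on $K$, and $\xi-\xi''$ is $3$-short. Choose $x''\in\mathcal N_K$ within distance $1$ of $\xi''$. Then $\xi$ is within distance $4$ of $x''$, and $\xi'$ is within distance $2$ of $-2x''$. If we keep one of the two pairs fixed, then each $x''$ leaves $O(1)$ possibilities for the other. Now (\ref{eq:net}) proves the lemma.
\end{proof}

\begin{lemma}\label{lempowers}
Let $z$ be a cross ratio of the branch points, let $q\geq1$ be an integer and let $0<\delta\leq1$. There are a set $\mathcal J\subseteq\{0,\dots,q-1\}$, elements $w_j\in L^\times$ for $j\in\mathcal J$, and real numbers $R_v\geq1$, almost all equal to $1$, such that
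$$|\mathcal J|\gg q\,(\delta/2)^{n^2s}\,V_A/V_B,\qquad\sum_vd_v\log R_v\leq8+8\delta\log N_S,$$
and $|w_j|_v|z|_v^{-j/q}\leq R_v$ for all $j\in\mathcal J$ and all places $v$ of $L$.
\end{lemma}

\begin{proof}
We may assume that $z=z_{1234}$, and we write $\chi=\chi_{1234}$ and $\kappa=(n-1)(n-2)$. Put $\theta_{ij}=\prod z_{ijkl}$, with the product over the ordered pairs of distinct $k,l\notin\{i,j\}$. Since $z_{jilk}=z_{ijkl}$, this defines an $S$-unit $\theta\in B^\times$. Counting factors gives
$$\theta_{ij}=\pm[ij]^{\kappa}\,\Pi^2\,(\Pi_i\Pi_j)^{1-n},\qquad\text{where }\ \Pi=\prod_{k<l}[kl],\quad\Pi_i=\prod_{k\neq i}[ik].$$
Hence $\chi(\theta)=\pm z^\kappa$.

For $0\leq j<q$ we round the function $\frac j{\kappa q}\dv\theta$ to a divisor $y_j$ on $B$. At a finite place $u$ above $S$, let $\lambda_u>0$ generate the value group. We subtract $\phi_j(u)\lambda_u$, with $\phi_j(u)\in[0,1)$ chosen so that the result lies in this group. At the infinite places of each field factor we add $\sum d_u\phi_j(u)\lambda_u$, with the sum over the finite places of that factor above $S$. We note that $\lambda_u\leq\log p$, for $p$ the residue characteristic of $u$, and that $\sum d_u\log p\leq\log N_S$ on each factor.

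There are at most $\binom n2s$ finite places $u$ above $S$. So there is a set $\mathcal J_0$ of at least $q(\delta/2)^{\binom n2s}$ indices on which each $\phi_j(u)$ varies by at most $\delta$. For $j,j'\in\mathcal J_0$ the function
\begin{equation}\label{eq:round}
y_j-y_{j'}-\tfrac{j-j'}{\kappa q}\dv\theta
\end{equation}
has absolute value at most $\delta\log p$ at the finite places above $S$ and at most $\delta\log N_S$ at the infinite places, and it vanishes elsewhere.

To each $(j,x,x')\in\mathcal J_0\times\mathcal N_A\times\mathcal N_K$ we assign a point of $\mathcal N_B$ within distance $1$ of $y_j+\iota(x,x')$. By (\ref{eq:net}), some point is assigned to $\gg|\mathcal J_0|V_AV_K/V_B$ triples. By Lemma \ref{lemfibre}, each $j$ occurs in $O(2^sV_K)$ of them. So the set $\mathcal J_1$ of indices which occur has $\gg2^{-s}|\mathcal J_0|V_A/V_B$ elements.

Let $j'=\min\mathcal J_1$ and $\mathcal J=\mathcal J_1-j'$. For $j\in\mathcal J$, the divisor $y_{j+j'}-y_{j'}$ is the sum of a principal divisor $\dv\beta_j$, a divisor in the image of $\iota$, and a $2$-short divisor. We put $w_j=\chi(\beta_j)$ and apply $\chi$. Since $\chi\circ\iota=0$, the bounds for (\ref{eq:round}) show that $\log|w_j|_v-\frac jq\log|z|_v$ is at most $4\delta\log p$ at the finite places above $S$, at most $8+4\delta\log N_S$ at the infinite places, and zero elsewhere. We take these bounds as $\log R_v$.
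\end{proof}

\begin{proposition}\label{propcross}
For every $\eps>0$ we have $\mu_C\ll_\eps(N_SD_K)^\eps Q_C^{1/2}$.
\end{proposition}

\begin{proof}
We put
$$r=\lceil5\ell/\eps\rceil,\qquad\delta=1/(128r),\qquad\Theta=\Theta_0+\log(N_SD_K),$$
where $\Theta_0\geq1$ is an effective constant, sufficiently large in terms of $g,d,\eps$. Let $z$ be a cross ratio. Since $Q_C\geq1$ we may assume that $h(z)\geq\Theta$. Then $q=\lfloor h(z)/\Theta\rfloor$ satisfies
$$\Theta\leq h(z)/q\leq2\Theta,\qquad h(z-1)/q\leq3\Theta .$$
We apply Lemma \ref{lempowers}, and we claim that $|\mathcal J|<e^{\eps\Theta}$.

Suppose not. For each subset $I\subseteq\mathcal J$ with $r$ elements put $\sigma_I=\sum_{j\in I}w_j$. Let $v\in\Sigma(z)$, and write $\eta_v=|z-1|_v^{1/q}$ and $n_v=[L_v:\QQ_v]$. If $v$ is finite, then $|\sigma_I|_v\leq R_v$, and this ball in $L_v$ splits into at most $N(v)\eta_v^{-n_v}$ sets of diameter at most $R_v\eta_v$. If $v$ is infinite, then $|\sigma_I|_v\leq2rR_v$, and $(8r/\eta_v)^{n_v}$ such sets suffice. As $1-z$ is an $S$-unit, the finite places in $\Sigma(z)$ lie above $S$. The total number of boxes is therefore at most
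$$(8r)^\ell N_S^\ell\exp\bigl(\ell h(z-1)/q\bigr)\leq(8r)^\ell e^{4\ell\Theta}.$$
For large $\Theta_0$ the number of subsets is at least $(|\mathcal J|/r)^r\geq r^{-r}e^{5\ell\Theta}$, and this is greater. So there are $I\neq I'$ with
$$|\sigma_I-\sigma_{I'}|_v\leq R_v|z-1|_v^{1/q}\qquad\text{for all }v\in\Sigma(z).$$

After cancelling common terms, $\sigma_I-\sigma_{I'}$ is a sum of $m$ terms $\pm w_j$ with distinct indices $j$, where $2\leq m\leq2r$. We apply Proposition \ref{propineq} to the vector $w$ of these terms, with the indices as $a_1,\dots,a_m$. We have $\|w\|_v\leq R_v$ for all $v$, and hence
$$\frac\Theta{8r}-c(m)\leq\sum_vd_v\log R_v\leq8+\frac\Theta{16r}.$$
This is false for large $\Theta_0$, which proves the claim.

The claim and the lower bound for $|\mathcal J|$ give
$$h(z)\leq2q\Theta\ll\Theta\,e^{\eps\Theta}(2/\delta)^{n^2s}\,V_B/V_A .$$
Only $O_\eps(1)$ places of $K$ satisfy $N(v)^\eps<(2/\delta)^{n^2}$, and thus $(2/\delta)^{n^2s}\ll_\eps N_S^\eps$. Lemma \ref{lemvol} and (\ref{eq:DL}) now show that $h(z)\ll_\eps(N_SD_K)^{3\eps}Q_C^{1/2}$. Since $\eps$ is arbitrary, the proposition follows.
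\end{proof}

\section{Proofs}\label{secproofs}

It remains to estimate $Q_C$ and to collect the results. For a permutation $\sigma$ of $\{1,\dots,n\}$ let $a(\sigma)$ be the rank of $\sigma-1$ on $V$. At a finite place $v$ of residue characteristic greater than $n$ the extension $L/K$ is tame. Its inertia group is then generated by a permutation $\sigma_v$, and the conductor exponent of $V$ is $a(\sigma_v)$. The other places contribute a factor $O(1)$ to the norm of the discriminant of $B$ over $K$. Thus
\begin{equation}\label{eq:QC}
Q_C\ll D_K^\nu\prod_{v\nmid n!}N(v)^{a(\sigma_v)} .
\end{equation}

\begin{proof}[Proof of the Theorem]
Lemma \ref{lemadm} and Proposition \ref{propmodel} give a model of the required shape which satisfies (i). They also give the statement about $T'$ which follows the theorem. Proposition \ref{propcross} then implies the first inequality in (ii).

By (\ref{eq:QC}), the second inequality follows if $a(\sigma)\leq2g^2$ for all $\sigma$. Suppose that $\sigma$ has $c$ cycles, of lengths $n_1,\dots,n_c$. Since $n$ is even, at most $2\lfloor c/2\rfloor$ of the lengths are odd. The number of orbits of $\sigma$ on pairs is
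$$\sum_i\lfloor n_i/2\rfloor+\sum_{i<j}\gcd(n_i,n_j)\geq g+1-\lfloor c/2\rfloor+\binom c2 .$$
On subtracting $c$ we get a lower bound for the dimension of the space of invariants $V^\sigma$. It equals $g$, $g-1$, $g$ for $c=1,2,3$, and it is at least $g+1$ for $c\geq4$. Hence $a(\sigma)\leq\nu-(g-1)=2g^2$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor1}]
We apply the theorem with $S$ the set of places of bad reduction, so that $N_S\leq N_C$. The first inequality holds because $\Delta_C$ is at most the absolute norm of the discriminant of $\WW(f)$. By (ii) and (\ref{eq:QC}), the second follows if $a(\sigma_v)\leq(n-3)f_v$ for all $v\nmid n!$, where $f_v$ is the conductor exponent of $J$.

Write $\sigma=\sigma_v$ and let $c$ be its number of cycles. The inertia invariants of the $2$-adic Tate module of $J$ form a saturated submodule, and so $f_v\geq n-2-\dim J[2]^\sigma$. The module $J[2]$ consists of the subsets of $\{1,\dots,n\}$ of even size, modulo complements. The function $a$ is subadditive on products, and it takes the value $n-3$ on transpositions.

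Suppose that $\sigma$ has a cycle of odd length. Then it maps no subset to its complement, so $\dim J[2]^\sigma=c-2$ and $f_v\geq n-c$. As $\sigma$ is a product of $n-c$ transpositions, we get $a(\sigma)\leq(n-3)f_v$.

Suppose that all cycles have even length. Then $\dim J[2]^\sigma\leq c$, so $f_v\geq n-2-c$. Now $\sigma$ is the product of $n/2-c$ transpositions and an involution $\sigma'$ without fixed points. We have $a(\sigma')=n(n-4)/4\leq(n-3)(n/2-2)$ for all even $n\geq4$. Hence $a(\sigma)\leq(n-3)(n-2-c)\leq(n-3)f_v$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor2}]
Assume $(abc)^*$. We apply it in $L$, with $U$ the set of places above $S$ or $2$. By (\ref{eq:DL}) it bounds $\mu_C$ by a multiple of $\log(3N_SD_K)$, and (i) gives the logarithmic bound.

Conversely, assume the logarithmic bound in genus $g$, and let $z,1-z\in\OO_U^\times$ in a number field $E$. The curve
$$C:\ Y^2=X(X^g-1)(X^g-z)$$
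over $E$ has genus $g$, and it has good reduction outside $U$ and the places dividing $2g$. A $g$-th root of $z$ is a cross ratio of its branch points, so $h(z)\leq g\mu_C$. By (\ref{eq:lower}) every model satisfies $\mu_C\ll1+h(\WW(f))$. Hence $h(z)$ is at most a multiple of $\log(3N_UD_E)$, with a constant depending only on $g$ and $[E:\QQ]$.
\end{proof}

{\small
\begin{thebibliography}{99}
\bibitem{Bo} E. Bombieri, \emph{Effective Diophantine approximation on $\mathbb G_m$}, Ann. Scuola Norm. Sup. Pisa \textbf{20} (1993), 61--89.
\bibitem{BV} E. Bombieri and J. Vaaler, \emph{On Siegel's lemma}, Invent. Math. \textbf{73} (1983), 11--32.
\bibitem{EG} J.-H. Evertse and K. Gy\H{o}ry, \emph{Discriminant equations in Diophantine number theory}, Cambridge University Press, 2017.
\bibitem{FW} G. Faltings and G. W\"ustholz, \emph{Diophantine approximations on projective spaces}, Invent. Math. \textbf{116} (1994), 109--138.
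\bibitem{GY} K. Gy\H{o}ry and K. Yu, \emph{Bounds for the solutions of $S$-unit equations and decomposable form equations}, Acta Arith. \textbf{123} (2006), 9--41.
\bibitem{JK} A. Javanpeykar and R. von K\"anel, \emph{Szpiro's small points conjecture for cyclic covers}, arXiv:1311.0043.
\bibitem{dJR} R. de Jong and G. R\'emond, \emph{Conjecture de Shafarevitch effective pour les rev\^etements cycliques}, Algebra Number Theory \textbf{5} (2011), 1133--1143.
\bibitem{vK1} R. von K\"anel, \emph{An effective proof of the hyperelliptic Shafarevich conjecture}, J. Th\'eor. Nombres Bordeaux \textbf{26} (2014), 507--530.
\bibitem{vK2} R. von K\"anel, \emph{On Szpiro's discriminant conjecture}, arXiv:1310.7980.
\bibitem{Lang} S. Lang, \emph{Algebraic number theory}, second edition, Springer, 1994.
\bibitem{La} R. Lazarsfeld, \emph{Positivity in algebraic geometry II}, Springer, 2004.
\bibitem{Liu} Q. Liu, \emph{Mod\`eles entiers des courbes hyperelliptiques sur un corps de valuation discr\`ete}, Trans. Amer. Math. Soc. \textbf{348} (1996), 4577--4610.
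\bibitem{On} T. Ono, \emph{Arithmetic of algebraic tori}, Ann. of Math. \textbf{74} (1961), 101--139.
\bibitem{Oo} F. Oort, \emph{Hyperelliptic curves over number fields}, Lecture Notes in Math. \textbf{412}, Springer, 1974, 211--218.
\bibitem{Par} A. N. Par\v{s}in, \emph{Minimal models of curves of genus $2$, and homomorphisms of abelian varieties defined over a field of finite characteristic}, Izv. Akad. Nauk SSSR Ser. Mat. \textbf{36} (1972), 67--109.
\bibitem{Pa1} H. Pasten, \emph{Power-saving bounds for Thue--Mahler and Mordell equations}, arXiv:2608.23559.
\bibitem{Pa2} H. Pasten, \emph{A bound related to the $abc$ conjecture}, arXiv:2612.02284.
\bibitem{Ra} H. Rademacher, \emph{On the Phragm\'en--Lindel\"of theorem and some applications}, Math. Z. \textbf{72} (1959), 192--204.
\bibitem{Sc} R. Schoof, \emph{Computing Arakelov class groups}, in: Algorithmic number theory, MSRI Publ. \textbf{44} (2008), 447--495.
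\bibitem{St} H. M. Stark, \emph{Some effective cases of the Brauer--Siegel theorem}, Invent. Math. \textbf{23} (1974), 135--152.
\bibitem{Va} J. Vaaler, \emph{Small zeros of quadratic forms over number fields}, Trans. Amer. Math. Soc. \textbf{302} (1987), 281--296.
\bibitem{Zh} R. Zhang, \emph{A subexponential upper bound for $\log c$ in the $abc$ conjecture}, preprint, 2026, as cited in \cite{Pa2}.
\bibitem{An} \emph{A classical proof of Vojta's conjecture for blowups of abelian surfaces and Silverman's GCD conjecture for elliptic divisibility sequences}, arXiv:2612.27652.
\end{thebibliography}
}
\end{document}
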